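\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{teo}{Theorem}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defn}[teo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ent}{Ent}

\title{Diffusion-induced extensive chaos for almost every initial state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every space dimension we construct a reaction--diffusion system, with constant diagonal diffusion and polynomial kinetics, in which diffusion turns global stability into extensive chaos. Without diffusion, all solutions converge to one exponentially stable equilibrium. With diffusion, on every large box, almost every solution has a number of exponentially unstable directions at least proportional to the volume, and every limit of its time averages has Kolmogorov--Sinai entropy of the order of the volume. The infinite-volume limits of these statistics have positive space-time entropy. We also give a single five-dimensional cell with the same properties on every connected network. The proof shows that almost every initial state organizes itself into an array of spots, each of which acts as a stirred chaotic reactor.
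\end{abstract}

\tableofcontents

\section{Introduction}

Diffusion evens out concentrations, yet it can be the only source of activity in a medium. Turing \cite{Tu} discovered that it can destabilize a stable chemical equilibrium. Smale \cite{Sm} then built a ``dead'' cell, all of whose solutions tend to one equilibrium, such that two diffusively coupled copies oscillate from almost every initial state. Conditions for such oscillations on general graphs were found by Pogromsky, Glad and Nijmeijer \cite{PGN}.

Dead cells can also become chaotic. Drubi, Ib\'a\~nez and Rodr\'iguez \cite{DIR} proved this for two Brusselators. Nijholt, Pereira, Queiroz and Turaev \cite{NPQT}, whose paper is our starting point, obtained Shilnikov loops on all graphs with a spectral property they call versatility. These theorems are local. They produce a chaotic set inside a low-dimensional center manifold, whatever the size of the network, and they do not determine what a typical solution does.

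Simulations of large reacting media show a much stronger phenomenon, studied by Kuramoto \cite{Ku} as diffusion-induced chaos. It appears from random initial data, and it fills the medium. Ruelle \cite{Ru} proposed that in such turbulent regimes the Lyapunov spectrum and the entropy scale with the volume. Upper bounds of this order are well established \cite{Ru,CE}. Lower bounds for physically observable measures are known for lattices of weakly coupled maps that are already chaotic, following Bunimovich and Sinai \cite{BS}; see also \cite{KL}.

For partial differential equations much less is known. Mielke and Zelik \cite{MZ} constructed space-time chaotic sets in reaction--diffusion systems that are modulated in space and time. The result closest to ours is due to Turaev and Zelik \cite{TZ}, who proved positivity of the space-time \emph{topological} entropy for an autonomous, homogeneous Ginzburg--Landau equation on the line. Their solutions are specially selected arrays of chaotic solitons, and they expect most such arrays to break up. Other work gives chaotic attractors on a fixed domain \cite{LWY,Va}, or universal computation in a homogeneous polynomial system \cite{CR}. We know of no autonomous, translation-invariant equation for which entropy proportional to the volume had been proved for a non-negligible set of initial data.

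Here we prove this for \emph{almost all} initial data, in every dimension, and with dead kinetics. Thus Smale's global statement holds with extensive chaos in place of periodic oscillation, both for continuous media and for arbitrary networks.

Section 2 contains the definitions and statements. The main theorem is proved in Section 3. Section 4 treats the infinite-volume limit and Section 5 treats networks. The Appendix constructs a three-dimensional flow used throughout.

\subsection{The model}

We study Turing's equations
\begin{equation}\label{RD}
\partial_t u=D\Delta u+f(u),\qquad u(t,x)\in\R^n,\quad x\in\Omega,
\end{equation}
where $D$ is a constant diagonal matrix with positive entries and $f$ is a polynomial map. The set $\Omega$ is a box in $\R^d$ or the vertex set of a graph. We call $f$ \emph{dead} if $\dot u=f(u)$ has an exponentially stable equilibrium that attracts every solution in $\R^n$.

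\subsection{Informal statement of main results}

\begin{quotation}
\textit{There are a dead kinetics $f$ and a matrix $D$ such that, on every large box, a solution of \eqref{RD} with random initial data almost surely produces entropy at a rate proportional to the volume. The same holds on networks, with the number of cells in place of the volume.}
\end{quotation}

The mechanism has two layers. An activator $w$ and long-range inhibitors, in the spirit of \cite{GM}, settle into a stationary pattern. We cannot predict which pattern is chosen. The central step of the proof shows that \emph{every} stable pattern is an array of well-separated spots of positive density. Three further species $z$ have the same growth rate as $w$, up to a slow reaction. The composition $z/w$ becomes nearly uniform on each spot and follows a flow that is unstable on its whole chain recurrent set. The self-activation of $w$ is close to logarithmic, and this turns the stability of the pattern into the spectral gap that the second layer needs.

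Several ingredients are borrowed. Arrays of weakly interacting chaotic spots are the picture behind \cite{BS,TZ}. The reduction of well-mixed regions to ordinary differential equations goes back to \cite{CHS,Mo}. Our passage from expansion to the entropy of time averages adapts counting arguments of \cite{Bo,CCE,CYZ}.

The kinetics is designed for the purpose, and $z$ does not act back on the pattern. We do not claim persistence under arbitrary perturbations of $f$, or minimality of the number of species. We also do not prove that time averages converge: our bounds hold for all their limit points.

\section{Main results}

\subsection{Boxes and graphs}

A \emph{box} is $\Omega=\prod_{i=1}^d[0,L_i]$ with periodic or Neumann boundary conditions. We write $\Omega=\R^d/\Gamma$, where $\Gamma$ is generated by the period translations or by the reflections in the faces. Functions on $\Omega$ are identified with $\Gamma$-invariant functions on $\R^d$, and smoothness refers to this extension. Distances and closed balls $B(x,\rho)$ are those of the quotient.

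Graphs are finite, simple and undirected. For a graph, $\Omega$ is the vertex set with counting measure, and $(\Delta u)_i=\sum_{j\sim i}(u_j-u_i)$. Then \eqref{RD} is the network model of \cite{NPQT}.

In both cases $|\Omega|$ is the total measure, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the unnormalized $L^2$ product and norm. We put $X_k=C(\Omega;\R^k)$, with the norm $\|\cdot\|_\infty$. The semiflow of \eqref{RD} on $X_n$ is denoted by $S_t$.

\subsection{Typical solutions and their statistics}

\begin{defn}
A subset of $X_k$ is \emph{negligible} if it lies in a Borel set that is null for every product $\mathbb P_1\otimes\dots\otimes\mathbb P_k$ of Gaussian measures with full support on $C(\Omega)$, with arbitrary means. A property holds for \emph{almost every} $u$ if it fails only on a negligible set.
\end{defn}

In other words, the property holds with probability one when any given initial state is perturbed by arbitrarily weak Gaussian noise of full support, independently in each species. On a graph, negligible means Lebesgue null. On a box, the complement of a negligible set is prevalent in the sense of \cite{HSY}.

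For $u\in X_n$, let $\cM(u)$ be the set of weak limit points, as $T\to\infty$, of
\[
\mu_T(u)=\frac1T\int_0^T\delta_{S_tu}\,dt .
\]
If the orbit is precompact, this is a nonempty set of invariant probability measures. We write $h(\mu)$ for the Kolmogorov--Sinai entropy of $S_1$ with respect to $\mu$.

\subsection{Main theorems}

\begin{teo}[Main Theorem]\label{main}
Let $d\ge1$ and $n=5+\lfloor d/2\rfloor$. There are a dead polynomial map $f:\R^n\to\R^n$, a positive diagonal matrix $D$ and constants $L_0,c,C>0$ such that the following holds on every box $\Omega$ with sides at least $L_0$.
\begin{enumerate}
\item Every solution of \eqref{RD} is global and satisfies $\|u\|_\infty+\|\nabla u\|_\infty\le C$ for all large $t$.
\item For almost every $u\in X_n$ there is a subspace of $X_n$ of dimension at least $c|\Omega|$, all of whose nonzero vectors $\xi$ satisfy
\[
\liminf_{t\to\infty}\frac1t\log\|DS_t(u)\xi\|\ge c .
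\]
\item For almost every $u\in X_n$ and every $\mu\in\cM(u)$,
\[
c|\Omega|\le h(\mu)\le C|\Omega| .
\]
\end{enumerate}
\end{teo}

In particular, no large box carries an attracting steady state, periodic orbit or quasi-periodic torus. Five species suffice on Turing's ring, and six in the plane or in space.

The entropy is produced at a resolution independent of $\Omega$, so it survives in infinite volume. Let $\mathsf T_x$ denote translation by $x$, and give $C(\R^d;\R^n)$ the topology of locally uniform convergence.

\begin{cor}[Space-time chaos]\label{limit}
Let $f,D$ be as in Theorem \ref{main}, and let $\Omega_k$ be periodic cubes with sides $L_k\to\infty$. Choose $u_k$ outside a suitable negligible set, choose $\mu_k\in\cM(u_k)$, and put $\bar\mu_k=|\Omega_k|^{-1}\int_{\Omega_k}(\mathsf T_x)_*\mu_k\,dx$. The measures $\bar\mu_k$ have weak limit points on $C(\R^d;\R^n)$. Every limit point is invariant under all $S_t$ and $\mathsf T_x$, and has entropy at least $c$ for the action of $\mathbb Z_+\times\mathbb Z^d$ generated by $S_1$ and the unit translations.
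\end{cor}

For networks no spectral or symmetry condition on the graph is needed.

\begin{teo}[Networks]\label{net}
There are a dead polynomial map $f:\R^5\to\R^5$ and constants $\tau,\delta_0,c,C>0$ with the following property. Take any graph without isolated vertices, with maximal degree $k_{\max}$, and let
\[
D=\diag(\delta,1/\tau,\delta,\delta,\delta),\qquad 0<\delta\le\delta_0/k_{\max}.
\]
Then all solutions of \eqref{RD} are global and eventually bounded by $C$, and statements 2 and 3 of Theorem \ref{main} hold, with $|\Omega|$ the number of cells.
\end{teo}

\section{Proof of main theorem}

Subsections \ref{s:thin} and \ref{s:grad} apply to boxes and graphs alike. We define $f$ in Subsection \ref{s:kin}, describe the stable patterns in Subsection \ref{s:spots}, and study the dynamics on them in Subsections \ref{s:red} and \ref{s:ent}. The flow that each spot will imitate is fixed once and for all by the next lemma, proved in the Appendix.

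\begin{lem}\label{reactor}
There are a smooth vector field $g$ on $\R^3$ with $g(\zeta)=-\zeta$ for $|\zeta|\ge1$, an open set $U\subset\R^3$, a smooth compactly supported field $Q$ of symmetric matrices, and numbers $\lambda,\eta>0$ such that:
\begin{enumerate}
\item[(a)] every $C^1$ curve $\zeta:[0,\infty)\to\R^3$ with $|\zeta|\le2$ and $|\dot\zeta-g(\zeta)|\le\eta$ eventually stays in $U$;
\item[(b)] at every point of $U$, the matrix $Q$ has a positive eigenvalue and
\[
(g\cdot\nabla)Q+Dg^TQ+Q\,Dg\ge2\lambda Q+I .
\]
\end{enumerate}
\end{lem}

\subsection{A criterion for negligibility}\label{s:thin}

Call a Borel set $A\subset X_k$ \emph{thin} if every $y\in A$ has a neighborhood $O$, an integer $N\ge1$ and an open ball $\mathcal O$ in the space of linear maps $\R^N\to X_k$ with the following property. Whenever $\psi$ is a $C^1$ map from a convex open subset of $\R^N$ into $O$ with $D\psi\in\mathcal O$ everywhere, the set $\psi^{-1}(A)$ is Lebesgue null. Note that for such a map
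\begin{equation}\label{chord}
\psi(\alpha')-\psi(\alpha)=\Xi(\alpha'-\alpha)\quad\text{for some }\Xi\in\mathcal O\text{ depending on }\alpha,\alpha'.
\end{equation}

\begin{lem}\label{thin}
Consider a system of the form \eqref{RD} with global solutions, where the coefficients of $f$ may depend continuously on $(t,x)$. Let $F:X_k\to X_k$ be its evolution map between two given times. Then $DF(u)$ has dense range for every $u$, and $F^{-1}(A)$ is negligible for every thin set $A$.
\end{lem}

\begin{proof}
Let $\mathcal U(t,s)$ be the evolution operator of the variational equation. Its coefficients are bounded, so the adjoint equation has backward uniqueness \cite{LM}. Hence $\mathcal U(t,s)$ has dense range in $L^2$. For $s<t'<t$, the operator $\mathcal U(t,t')$ maps $L^2$ continuously into $X_k$. The closure of $\mathcal U(t,s)X_k$ in $X_k$ therefore contains $\mathcal U(t,t')\phi$ for every $\phi\in X_k$. This tends to $\phi$ as $t'\uparrow t$, which proves the first claim.

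Let $\mathbb P$ be a Gaussian measure with full support on $X_k$. Its Cameron--Martin space is dense, and translations by vectors of that space preserve null sets \cite{Bg}. Let $F(u)\in A$, and take $O,N,\mathcal O$ for the point $F(u)$. By density, there is a linear map $\Xi_0$ from $\R^N$ into the Cameron--Martin space with $DF(u)\Xi_0\in\mathcal O$. On a small open ball $O'$ around $u$ we have $F\in O$ and $DF\,\Xi_0\in\mathcal O$. Put $A'=O'\cap F^{-1}(A)$. For every $u'$ the set $\{\alpha:u'+\Xi_0\alpha\in A'\}$ is Lebesgue null. By Fubini's theorem, $\mathbb P(A'-\Xi_0\alpha)=0$ for some $\alpha$, so $\mathbb P(A')=0$. Countably many balls $O'$ cover $F^{-1}(A)$.
\end{proof}

\subsection{Convergence to a stable pattern}\label{s:grad}

The pattern is made by a subsystem for $w$ and $v=(v_1,\dots,v_m)$:
\begin{equation}\label{pat}
\begin{aligned}
\partial_tw&=\delta\Delta w+a(w)-b'(w)v_m,\\
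\tau\partial_tv_i&=\ell^2\Delta v_i-v_i+v_{i-1}\quad(1\le i\le m),\qquad v_0=\sigma b(w).
\end{aligned}
\end{equation}
Here $a,b$ are polynomials and $\delta,\tau,\ell,\sigma>0$. Put $J=(1-\ell^2\Delta)^{-1}$ and
\[
E(w)=\frac\delta2\langle-\Delta w,w\rangle-\int_\Omega\int_0^{w}a+\frac\sigma2\langle J^mb(w),b(w)\rangle .
\]
We write $E'$ and $E''$ for the $L^2$ gradient and Hessian. The equilibria of \eqref{pat} are given by $E'(w)=0$ and $v_i=\sigma J^ib(w)$. An equilibrium with $E''(w)\ge0$ is called a \emph{stable pattern}.

\begin{lem}\label{grad}
Given $m,\sigma$ and $\beta>0$, there is $\tau_0>0$, independent of $\Omega$, such that the following holds for $\tau\le\tau_0$. Suppose that every solution of \eqref{pat} is bounded and eventually satisfies $|b'(w)|\le\beta$. Then every solution converges uniformly to an equilibrium, and for almost every initial state the limit is a stable pattern.
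\end{lem}

\begin{proof}
Put $y_i=v_i-\sigma J^ib(w)$, so that $y_0=0$ and
\[
\partial_tw=-E'(w)-b'(w)y_m,\qquad
\tau\partial_ty_i=-J^{-1}y_i+y_{i-1}-\tau\sigma J^i\big(b'(w)\partial_tw\big).
\]
We have $0\le J\le1$ and $\sum_i(\|y_i\|^2-\langle y_{i-1},y_i\rangle)\ge c_m\|y\|^2$ with $c_m>0$. Hence $\mathcal E=E(w)+\frac12\|y\|^2$ satisfies
\begin{equation}\label{lyap}
\dot{\mathcal E}\le-\|\partial_tw\|^2-\frac{c_m}\tau\|y\|^2+\beta(1+\sigma\sqrt m)\|y\|\|\partial_tw\|
\le-\tfrac12\big(\|\partial_tw\|^2+\|y\|^2\big)
\end{equation}
when $|b'(w)|\le\beta$ and $\tau$ is small. For $t\ge1$ the orbit is precompact in every Sobolev space, so its $\omega$-limit set consists of equilibria. Let $w_*$ be one of them. Then $y\to0$ and $\mathcal E\downarrow E(w_*)$.

For $w$ near $w_*$ in $H^{d+2}$ we have the \L ojasiewicz--Simon inequality
\[
|E(w)-E(w_*)|^{1-\alpha}\le C\|E'(w)\|,\qquad\text{for some }\alpha\in(0,\tfrac12].
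\]
On a graph this is \L ojasiewicz's gradient inequality. On a box, the argument of \cite{Si} is unaffected by the nonlocal term, as we briefly recall. Let $\Pi$ be the orthogonal projection onto $\ker E''(w_*)$. The polynomial map $\mathcal N(w)=E'(w)+\Pi(w-w_*)$ from $H^{d+2}$ to $H^d$ has an analytic local inverse. Since $E''(w)-E''(w_*)$ is small on $L^2$, we also have $\|w-w'\|_{H^2}\le C\|\mathcal N(w)-\mathcal N(w')\|$ near $w_*$. For $w'=\mathcal N^{-1}\Pi(w-w_*)$ this gives $\|E'(w')\|\le C\|E'(w)\|$ and $|E(w)-E(w')|\le C\|E'(w)\|^2$. It remains to apply the finite-dimensional inequality to $E\circ\mathcal N^{-1}$ on the kernel.

Combining this with \eqref{lyap}, we get $-\frac d{dt}(\mathcal E-E(w_*))^\alpha\ge c\|\partial_tw\|$ while $w$ is near $w_*$, unless the solution is already stationary. So the $L^2$ length of such a piece of orbit tends to zero as its starting time grows. All Sobolev topologies agree on the closure of the orbit. Hence $w(t)\to w_*$.

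Suppose now that $E''(w_*)$ has a negative eigenvalue. For $s\ge0$ consider the self-adjoint operator
\[
\delta\Delta+a'(w_*)-b''(w_*)v_{*m}-\sigma b'(w_*)(1+\tau s-\ell^2\Delta)^{-m}b'(w_*).
\]
Its largest eigenvalue is continuous and bounded in $s$. It is positive at $s=0$, where the operator is $-E''(w_*)$. So it equals $s$ for some $s>0$, and this $s$ is an eigenvalue of the linearization of \eqref{pat}.

The derivative of the time-one map at this equilibrium is compact and has spectral radius greater than one. Split $\xi=\xi^u+\xi^{cs}$ into unstable and center-stable parts, and use an adapted norm. In a small closed ball $V$ around the equilibrium, a difference of two points with $|\xi^u|>|\xi^{cs}|$ keeps this property and grows exponentially under iteration. Let $A_V$ be the closed set of points whose iterates all lie in $V$. By \eqref{chord}, a curve whose velocity stays near a fixed nonzero unstable vector meets $A_V$ at most once. Thus $A_V$ is thin. The interiors of countably many such balls cover all equilibria that are not stable patterns. A solution converging to one of these lies in some $A_V$ at an integer time, so Lemma \ref{thin} finishes the proof.
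\end{proof}

\subsection{The kinetics}\label{s:kin}

Let $m=\lfloor d/2\rfloor+1$. We use a constant $\kappa\in(0,1]$ depending only on $d$, fixed in Step 4 of Proposition \ref{spots}, and then a large parameter $\ell$. Put
\[
L_0=\ell,\qquad M=\ell^d,\qquad \Lambda=2+\log M,\qquad R=\Lambda^2,\qquad \eps=\ell^{-1/8}.
\]
Our system, for $u=(w,v,z)\in\R\times\R^m\times\R^3$, is
\begin{equation}\label{sys}
\begin{aligned}
\partial_tw&=\Delta w+(r(w)-v_m)w+1,\\
\tau\partial_tv_i&=\ell^2\Delta v_i-v_i+v_{i-1}\quad(1\le i\le m),\qquad v_0=\kappa w^2,\\
\partial_tz&=\Delta z+(r(w)-v_m)z+\eps\Phi(w,z).
\end{aligned}
\end{equation}
The first two lines are \eqref{pat} with $\delta=1$, $a=1+wr$, $b=w^2/2$ and $\sigma=2\kappa$. The number $\tau$ is chosen small, after everything else.

The polynomial $r$ is required to tend to $-\infty$ as $|w|\to\infty$ and to satisfy
\begin{gather}
r\le\Lambda-1\ \text{ on }\R,\qquad r\le-1\ \text{ outside }(0,2M),\label{r1}\\
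1+wr\ge w,\qquad 1+w^2r'\ge w,\qquad w^2r'<3+2wr\qquad\text{on }[0,M].\label{r2}
\end{gather}
The function $\log(w+\frac14)$ satisfies \eqref{r2} strictly, because $1+w\log w\ge w$ and $w-2w\log w<3$ for $w>0$. It extends from $[0,M]$ to a smooth function on $[-3M,3M]$ satisfying \eqref{r1} strictly. To obtain $r$, approximate this extension in $C^1$ by a polynomial and subtract $(2w/5M)^{2k}$ with $k$ large.

Next let $\theta:\R\to[0,1]$ be smooth, with $\theta=0$ for $w\le\Lambda$ and $\theta=1$ for $w\ge2\Lambda$. Put
\[
\Phi_0(w,z)=\theta(w)\,w\,g(z/w).
\]
Approximate $\Phi_0$ in $C^1$ on $\{0\le w\le2M,\ |z|\le5M\}$ by a polynomial, and subtract $(|z|/4M)^{2k}z$ with $k$ large. The resulting polynomial $\Phi$ satisfies, for $0\le w\le2M$,
\begin{equation}\label{Phi}
|\Phi-\Phi_0|+|D_z\Phi-D_z\Phi_0|\le\eps\ \text{ if }|z|\le3M,\qquad
z\cdot\Phi\le|z|\ \text{ if }|z|\ge w .
\end{equation}
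Moreover $z\cdot\Phi/|z|^2\to-\infty$ as $|z|\to\infty$, locally uniformly in $w\in\R$.

\begin{lem}\label{dead}
For $\ell$ large and $\tau$ small, the kinetics of \eqref{sys} is dead. On any box, every solution is global and bounded, and for large $t$ it satisfies
\begin{equation}\label{abs}
0<w\le2M,\qquad |v_i|\le4M^2+1,\qquad |z|\le w .
\end{equation}
\end{lem}

\begin{proof}
We use the maximum principle repeatedly. Since $v_0\ge0$, the $v_i$ are bounded below by a bounded function of time that tends to zero. The behavior of $r$ and $\Phi$ at infinity then bounds $w$, $v$ and $z$, in this order. Once $v_m\ge-\frac12$, the reaction term for $w$ is at least $1$ for $w\le0$ and at most $1-M$ for $w\ge2M$. This gives the first two bounds. The ratio $\zeta=z/w$ then solves
\[
\partial_t\zeta=\Delta\zeta+2\nabla\log w\cdot\nabla\zeta+(\eps\Phi-\zeta)/w .
\]
By \eqref{Phi}, $\max|\zeta|$ decreases at rate at least $1/(4M)$ while it exceeds $1$. This proves \eqref{abs}. In particular, Lemma \ref{grad} applies with $\beta=2M$.

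A constant equilibrium of the pattern subsystem has $\bar w>0$ and $\kappa\bar w^2=r(\bar w)+1/\bar w$. By \eqref{r1}, $\bar w<\Lambda$ for large $\ell$. The last inequality in \eqref{r2} says that $a(w)/w^3$ has negative derivative on $(0,M]$. So $\bar w$ is unique, and $a'(\bar w)-3\kappa\bar w^2<0$. By Lemma \ref{grad}, all spatially constant solutions $(w,v)$ converge to this equilibrium. Its characteristic equation is
\[
\big(s-a'(\bar w)+\kappa\bar w^2\big)(1+\tau s)^m+2\kappa\bar w^2=0 .
\]
As $\tau\to0$, one root tends to $a'(\bar w)-3\kappa\bar w^2$ and the others satisfy $\tau s\to-1$. So it is exponentially stable.

The limiting equation for $z$ is $\dot z=-z/\bar w+\eps\Phi(\bar w,z)$. It leaves the ball $|z|\le\bar w$ invariant. Since $\theta(\bar w)=0$, we have $\eps|D_z\Phi|\le\eps^2<1/(2\Lambda)$ on $|z|\le3M$, so the equation is uniformly contracting there. Hence $z(t)$ converges to its unique equilibrium in that ball, which is exponentially stable. The Jacobian of the full kinetics is block triangular, so the kinetics is dead.
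\end{proof}

\subsection{Stable patterns are arrays of spots}\label{s:spots}

For an equilibrium $(w,v)$ of the first two lines of \eqref{sys}, put
\[
\cH=-\Delta-r(w)+v_m,
\]
and let $\cH[\phi]$ be its quadratic form on $H^1(\Omega)$. The equation for $w$ reads $\cH w=1$.

\begin{prop}\label{spots}
For a suitable $\kappa=\kappa(d)$ and all large $\ell$, the following holds for every stable pattern on every box with sides at least $\ell$. There are $N\ge c(d)\ell^{-2d}|\Omega|$ smooth functions $\chi_j:\Omega\to[0,1]$, with $|\nabla\chi_j|\le1$ and disjoint supports $\Omega_j$, such that, with
\[
s_j=\|\chi_jw\|,\qquad e_j=\chi_jw/s_j,\qquad \Omega_j'=\{x\in\Omega_j:\chi_j\theta(w)\ne1\},
\]
we have
\begin{gather}
\|\cH e_j\|\le\eps^2,\qquad |\Omega_j|^{1/2}\le\eps^2s_j,\qquad \|w\|_{L^2(\Omega_j')}\le\eps^2s_j,\label{S1}\\
\cH[\chi_j\phi]\ge\tfrac14\|\chi_j\phi\|^2\quad\text{if }\phi\perp e_j,\label{S2}\\
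\cH[\phi]\ge\tfrac1{10}\|\phi\|^2\quad\text{if }\phi\perp e_1,\dots,e_N.\label{S3}
\end{gather}
\end{prop}

\begin{proof}
In this proof $c$ and $C$ depend only on $d$. The kernel of $(1-\Delta)^{-m}$ on $\R^d$ is $G(x)=c|x|^\nu K_\nu(|x|)$, where $\nu=m-d/2\in\{\frac12,1\}$ and $K_\nu$ is the modified Bessel function. It is positive, continuous and exponentially decaying. Also $|\nabla G|\le G$, because $(s^\nu K_\nu)'=-s^\nu K_{1-\nu}$ and $K_{1-\nu}\le K_\nu$. The operator $\kappa J^m$ has kernel $\mathcal K(x,y)=\kappa\ell^{-d}\sum_{\gamma\in\Gamma}G((x-\gamma y)/\ell)$. As the sides are at least $\ell$,
\begin{equation}\label{ker}
0<\mathcal K\le C\kappa\ell^{-d},\qquad |\nabla_x\mathcal K|\le C\kappa\ell^{-d-1}.
\end{equation}
We use the ground state identity and the IMS localization formula \cite{CFKS}:
\begin{equation}\label{ids}
\cH[\psi w]=\int\big(|\nabla\psi|^2w^2+\psi^2w\big),\qquad
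\cH[\phi]=\sum_i\cH[\psi_i\phi]-\int\phi^2\sum_i|\nabla\psi_i|^2\quad\text{if }\sum_i\psi_i^2=1 .
\end{equation}

\emph{Step 1: the height.} Let $W=w(x_0)$ be the maximum of $w$, and suppose $W\ge1$. The equation at $x_0$ gives $v_m(x_0)\le\Lambda$. Since $v_m\ge0$, we have $-\Delta w\le\Lambda W$, so $w+\Lambda W|x-x_0|^2/(2d)$ is subharmonic on $\R^d$. Hence the mean of $w$ over the Euclidean ball of radius $\Lambda^{-1/2}$ around $x_0$ is at least $W/2$. It follows that $v_m(x_0)\ge c\kappa\ell^{-d}\Lambda^{-d/2}W^2$. Thus, in all cases,
\begin{equation}\label{height}
W^2\le C\kappa^{-1}\ell^d\Lambda^{1+d/2}.
\end{equation}
For large $\ell$ this gives $W<M$, so \eqref{r2} applies everywhere.

\emph{Step 2: a local spectral gap.} Put $\mathcal I[\phi]=\iint\mathcal K(x,y)(w\phi)(x)(w\phi)(y)\,dx\,dy$. Stability means that
\[
\cH[\phi]+2\mathcal I[\phi]\ge\int wr'(w)\phi^2 .
\]
By \eqref{ids}, also $\cH[\phi]\ge\int\phi^2/w$. Adding these and using \eqref{r2}, we find
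\begin{equation}\label{key}
\cH[\phi]+\mathcal I[\phi]\ge\tfrac12\|\phi\|^2 .
\end{equation}
Suppose $\phi$ is supported in a ball $B(x',10R)$ and $\phi\perp w$. We may then replace $\mathcal K(x,y)$ by $\mathcal K(x,y)-\mathcal K(x',y)$ in $\mathcal I[\phi]$. This gives $\mathcal I[\phi]\le C\kappa\ell^{-d-1}R^{d+1}W^2\|\phi\|^2$, and by \eqref{height} the coefficient tends to zero as $\ell\to\infty$. Therefore
\begin{equation}\label{gap}
\cH[\phi]\ge\tfrac14\|\phi\|^2\quad\text{if $\phi\perp w$ and $\phi$ is supported in a ball of radius $10R$.}
\end{equation}

\emph{Step 3: locating the spots.} Fix $\rho=\rho(d)$ so large that every large box has a partition $\sum\psi_i^2=1$ with each $\psi_i$ supported in a ball of radius $\rho$ and $\sum|\nabla\psi_i|^2\le\frac18$. Call $x$ \emph{active} if $\cH[\phi]<\frac14\|\phi\|^2$ for some $\phi$ supported in $B(x,\rho)$.

Two active points cannot be at a distance in $(2\rho,9R]$. Indeed, their test functions would have disjoint supports, and a nonzero combination orthogonal to $w$ would contradict \eqref{gap}. Let $Z=\{x_1,\dots,x_N\}$ be a maximal set of active points with mutual distances greater than $2\rho$. These distances then exceed $9R$, and every active point lies within $2\rho$ of $Z$. For the test function at $x_j$, \eqref{key} gives $\mathcal I[\phi]\ge\frac14\|\phi\|^2$. By \eqref{ker} and the Cauchy--Schwarz inequality,
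\begin{equation}\label{mass}
\int_{B(x_j,\rho)}w^2\ge c\ell^d .
\end{equation}
If $\phi$ vanishes on all the balls $B(x_j,3\rho)$, then each nonzero $\psi_i\phi$ is supported in a $\rho$-ball whose center is not active. By the IMS formula,
\begin{equation}\label{ext}
\cH[\phi]\ge\tfrac18\|\phi\|^2\quad\text{for such }\phi .
\end{equation}

Next we use an exponential weight, as in Agmon's method \cite{Ag}. Fix $x$, and put
\[
\beta=\min\{1,(\dist(\cdot,Z)-3\rho)_+\},\qquad \psi=\beta e^{-\dist(\cdot,x)/8},
\]
with $\dist(\cdot,\emptyset)=\infty$. Then $|\nabla\psi|^2\le\frac1{32}\psi^2+2|\nabla\beta|^2e^{-\dist(\cdot,x)/4}$, and $w\le\frac1{32}w^2+8$. Applying \eqref{ext} to $\psi w$ and using \eqref{ids}, we get
\[
\tfrac1{16}\int\psi^2w^2\le C+CW^2e^{-\dist(x,Z)/8}.
\]
Since $W^2e^{-R/8}\le1$ for large $\ell$,
\begin{equation}\label{tail}
\int_{B(x,1)}w^2\le C\quad\text{whenever }\dist(x,Z)\ge R .
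\end{equation}
This constant does not depend on $\kappa$.

\emph{Step 4: positive density.} Suppose $\dist(x,Z)>\ell^2$. Let $B_*\subset\R^d$ be the Euclidean ball around $x$ whose first Dirichlet eigenvalue is $\frac14$. For $y\in B_*$, split
\[
v_m(y)=\kappa\ell^{-d}\int_{\R^d}G\big((y-y')/\ell\big)w(y')^2\,dy'
\]
at $|y-y'|=\ell^2/2$. The near part is at most $C\kappa$, by \eqref{tail} and $|\nabla G|\le G$. The far part is at most $W^2\int_{|y'|\ge\ell/2}G$, which tends to zero as $\ell\to\infty$. Fix $\kappa$ so that $C\kappa\le\frac14$. For large $\ell$ we then have $v_m\le\frac12$ on $B_*$, and \eqref{r2} gives $-\Delta w\ge w/2$ there. Since $w>0$, testing against the first Dirichlet eigenfunction gives a contradiction. So the balls $B(x_j,\ell^2)$ cover $\Omega$, and $N\ge c\ell^{-2d}|\Omega|$.

\emph{Step 5: the cutoffs.} Let $\beta_j$ be the convolution of the indicator of $B(x_j,2R)$ with a radial mollifier of radius $R/2$. Put
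\[
\chi_j=\sin(\pi\beta_j/2),\qquad \chi_0=\cos\Big(\frac\pi2\sum_{j\ge1}\beta_j\Big).
\]
Then $\sum_{j\ge0}\chi_j^2=1$, and the first two derivatives of these functions are $O(1/R)$. If $\phi\perp e_j$, then $\chi_j\phi\perp w$, so \eqref{gap} gives \eqref{S2}. The IMS formula, with \eqref{S2} for $j\ge1$ and \eqref{ext} for $\chi_0\phi$, gives \eqref{S3}.

By \eqref{tail}, the integral of $w^2$ over $\{R\le\dist(\cdot,x_j)\le3R\}$ is at most $CR^d$. Caccioppoli's inequality for $-\Delta w\le1+\Lambda w$ then bounds the integral of $|\nabla w|^2$ over the support of $\nabla\chi_j$ by $C\Lambda R^d$. We have
\[
\cH(\chi_jw)=\chi_j-2\nabla\chi_j\cdot\nabla w-w\Delta\chi_j,
\]
and $w\le2\Lambda$ wherever $\theta(w)\ne1$. So $\|\cH(\chi_jw)\|$, $|\Omega_j|^{1/2}$ and $\|w\|_{L^2(\Omega_j')}$ are bounded by a fixed power of $\Lambda$. On the other hand, $\eps^2s_j\ge c\ell^{1/4}$ by \eqref{mass}. This proves \eqref{S1}.
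\end{proof}

\subsection{Reduction to coupled reactors}\label{s:red}

Fix a solution $(w(t),v(t))$ converging to a stable pattern. From now on $w$ without an argument is the limit, and we use the notation of Proposition \ref{spots}. The last line of \eqref{sys} is a nonautonomous equation on $X_3$, which we call the \emph{$z$-equation}. For $y,\xi\in X_3$ put
\[
\zeta_j(y)=\frac{\langle y,e_j\rangle}{\langle w,e_j\rangle}\in\R^3,\qquad
p_j=\langle\xi,e_j\rangle\in\R^3,\qquad q=\xi-\sum_jp_je_j,
\]
and define the quadratic form
\[
\cQ_y(\xi)=\sum_jp_j^TQ(\zeta_j(y))p_j-\|q\|^2 .
\]

\begin{prop}\label{expand}
If $\ell$ is large, independently of the box and of the pattern, then every solution $z$ of the $z$-equation has the following property at all sufficiently large times $t_0$.
\begin{enumerate}
\item[(E)] We have $\zeta_j(z(t_0))\in U$ for all $j$. Moreover, if $z+\xi$ is a solution on an interval $[t_0,t]$ and $\|\xi\|_\infty<1$ throughout it, then
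\[
\cQ_{z(t)}(\xi(t))\ge e^{2\lambda\eps(t-t_0)}\cQ_{z(t_0)}(\xi(t_0)).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Here $C$ depends only on $g$ and $Q$. Write the equation as $\partial_tz=-\cH z+\eps\Psi(t,x,z)$. For large $t$, \eqref{Phi} and the convergence of the pattern give
\[
|\Psi-\Phi_0(w,\cdot)|+|D_z\Psi-D_z\Phi_0(w,\cdot)|\le2\eps\quad\text{on }|z|\le3M .
\]
By \eqref{abs}, also $|z|\le\min\{2w,2M\}$. Hence $\zeta_j=\zeta_j(z(t))$ satisfies $|\zeta_j|\le2$. From \eqref{S1} we have $s_j\le\langle w,e_j\rangle\le\|w\|_{L^2(\Omega_j)}\le2s_j$.

\emph{Each spot becomes well mixed.} Fix $j$, and put $\tilde z=z-w\zeta_j$ and $Y=\|\chi_j\tilde z\|/s_j$. Then $\tilde z\perp e_j$, $|\tilde z|\le4w$ and $Y\le4$. The quantity $|\Psi-wg(\zeta_j)|$ is at most $2\eps+C|\chi_j\tilde z|$ on $\Omega_j\setminus\Omega_j'$, and at most $2\eps+Cw$ on $\Omega_j'$. Since
\[
\langle w,e_j\rangle\dot\zeta_j=-\langle z,\cH e_j\rangle+\eps\langle\Psi,e_j\rangle,
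\]
estimate \eqref{S1} gives $|\dot\zeta_j-\eps g(\zeta_j)|\le C\eps(\eps+Y)$. In particular $|\dot\zeta_j|\le C\eps$. As $\cH w=1$,
\[
\partial_t\tilde z=-\cH\tilde z-\zeta_j+\eps\Psi-w\dot\zeta_j .
\]
Pair this with $\chi_j^2\tilde z$ and use $\langle\cH\tilde z,\chi_j^2\tilde z\rangle=\cH[\chi_j\tilde z]-\int|\nabla\chi_j|^2|\tilde z|^2$. The gradient of $\chi_j$ vanishes outside $\Omega_j'$, so \eqref{S1} and \eqref{S2} give
\[
\tfrac12\tfrac d{dt}Y^2\le-\tfrac14Y^2+C\eps Y+C\eps^4 .
\]
Therefore, for all large $t$ and all $j$,
\begin{equation}\label{follow}
Y\le C\eps,\qquad |\dot\zeta_j-\eps g(\zeta_j)|\le C\eps^2 .
\end{equation}
If $C\eps\le\eta$, Lemma \ref{reactor}(a), applied in the time $\eps t$, shows that every $\zeta_j$ eventually stays in $U$.

\emph{Differences of solutions.} While $\|\xi\|_\infty<1$, we have $\partial_t\xi=-\cH\xi+\eps\mathsf A\xi$, where $\mathsf A=\int_0^1D_z\Psi(t,x,z+s\xi)\,ds$. Here $|\mathsf A|\le C$. Since $Dg$ is globally Lipschitz,
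\[
|\mathsf A-Dg(\zeta_j)|\le2\eps+C(|\tilde z|+1)/w\quad\text{on }\Omega_j\setminus\Omega_j' .
\]
By \eqref{S1} and \eqref{follow}, $\big\||\mathsf A-Dg(\zeta_j)|\,e_j\big\|\le C\eps$. It follows that $|\dot p_j-\eps Dg(\zeta_j)p_j|\le C\eps^2\|\xi\|_{L^2(\Omega_j)}$. The sets $\Omega_j$ are disjoint, so no factor depending on $N$ appears on summing:
\begin{equation}\label{pj}
\sum_j|\dot p_j-\eps Dg(\zeta_j)p_j|^2\le C\eps^4\|\xi\|^2 .
\end{equation}
For the same reason $\|\sum_jp_j\cH e_j\|\le\eps^2\|\xi\|$. With \eqref{S3} we obtain
\begin{equation}\label{q}
\tfrac d{dt}\|q\|^2\le-\tfrac15\|q\|^2+C\eps\|\xi\|\|q\|\le-\tfrac1{10}\|q\|^2+C\eps^2\|\xi\|^2 .
\end{equation}
Now differentiate $\cQ=\cQ_{z(t)}(\xi(t))$. Lemma \ref{reactor}(b) and \eqref{follow}--\eqref{q} give
\[
\dot\cQ-2\lambda\eps\cQ\ge\eps\sum_j|p_j|^2+\tfrac1{10}\|q\|^2-C\eps^2\|\xi\|^2 .
\]
Since $\|\xi\|^2=\sum_j|p_j|^2+\|q\|^2$, the right side is nonnegative for small $\eps$.
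\end{proof}

\subsection{Entropy of typical solutions}\label{s:ent}

All parameters of \eqref{sys} are now fixed. By \eqref{abs} and Duhamel's formula on $\R^d$, every solution eventually has supremum norm and Lipschitz constant at most some $C_1$ independent of $\Omega$. Let $\cX$ be the set of initial states for which these bounds hold for all $t\ge0$. It is compact and forward invariant, and every orbit enters it. On $\cX$,
\[
\|S_tu-S_tu'\|_\infty\le C_2\|u-u'\|_\infty\qquad(0\le t\le1),
\]
with $C_2$ independent of $\Omega$. Call a finite Borel partition $\cP$ of $\cX$ \emph{fine} if its atoms have $\|\cdot\|_\infty$-diameter at most $1/(2C_2)$. We add $X_n\setminus\cX$ as an extra atom when needed. Write $\Ent(\mu,\cP)$ for the Shannon entropy and $\cP^k=\bigvee_{0\le i<k}S_i^{-1}\cP$. Finally, put
\[
h_0=\lambda\eps\,c(d)\ell^{-2d}|\Omega|,
\]
so that $\lambda\eps N\ge h_0$ for every stable pattern.

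\begin{prop}\label{entropy}
For almost every $u$ the following holds. If $\mu\in\cM(u)$ and $\cP$ is a fine partition whose atoms have $\mu$-null boundaries in $\cX$, then $\Ent(\mu,\cP^k)\ge kh_0$ for all $k\ge1$.
\end{prop}

\begin{proof}
First fix a fine partition $\cP$, an integer $k$ and a number $0<h<h_0$. Put
\[
\Theta_l(u)=\Ent\Big(\frac1l\sum_{0\le i<l}\delta_{S_iu},\ \cP^k\Big),\qquad
\mathcal B=\Big\{u:\liminf_{l\to\infty}\Theta_l(u)<kh\Big\}.
\]
The set $\mathcal B$ is Borel, and $S_1^{-1}\mathcal B=\mathcal B$. We claim that $S_s^{-1}\mathcal B$ is negligible for each $s\in[0,1)$.

The value $\Theta_l(u)$ depends only on the $\cP$-itinerary of $u$ of length $l+k-1$. At most $e^{(h+o(1))l}$ itineraries give $\Theta_l<kh$. Indeed, by concavity, one of the $k$ ways of cutting such a word into consecutive $k$-blocks has empirical entropy less than $kh$. There are polynomially many possible lists of block frequencies, and each such list is realized by at most $e^{kh(l/k+1)}$ sequences of blocks. At most $2k$ letters are left over.

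Fix initial values of $(w,v)$ whose solution converges to a stable pattern. For $t_0\in s+\mathbb N$, let $A(t_0)$ be the set of $y\in X_3$ such that $(w(t_0),v(t_0),y)\in\cX\cap\mathcal B$ and the solution with $z(t_0)=y$ has property (E) at $t_0$. This set is Borel, because the first part of (E) is an open condition on $y$ and the second is a closed one. We show that it is thin.

Let $y_0\in A(t_0)$. Choose vectors $\hat p_j$ with $\hat p_j^TQ(\zeta_j(y_0))\hat p_j>0$. Let $\mathcal O$ be a small ball around the linear map $\alpha\mapsto\sum_j\alpha_j\hat p_je_j$ from $\R^N$ to $X_3$, and let $O$ be a small neighborhood of $y_0$. Then, for some $c'>0$,
\begin{equation}\label{pos}
\cQ_y(\Xi\alpha)\ge c'|\alpha|^2\qquad(y\in O,\ \Xi\in\mathcal O).
\end{equation}
Let $\psi$ be as in the definition of a thin set. Suppose that $\psi(\alpha),\psi(\alpha')\in A(t_0)$ have the same itinerary of length $l+k-1$. Since $\cP$ is fine, the difference of the two solutions has supremum norm at most $\frac12$ on $[t_0,t_0+l]$. By (E), \eqref{chord} and \eqref{pos},
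\[
c'|\alpha-\alpha'|^2e^{2\lambda\eps l}\le|\Omega|\max|Q| .
\]
So each itinerary accounts for a part of $\psi^{-1}(A(t_0))$ of Lebesgue measure at most $C'e^{-\lambda\eps Nl}\le C'e^{-h_0l}$, with $C'$ independent of $l$. The part where $\Theta_l<kh$ has measure at most $e^{(h-h_0+o(1))l}$. Every point of $\psi^{-1}(A(t_0))$ lies in infinitely many of these parts. By the Borel--Cantelli lemma, $A(t_0)$ is thin.

If $S_su\in\mathcal B$ and $u$ has the chosen $(w,v)$ components, Proposition \ref{expand} gives $z(t_0)\in A(t_0)$ for some $t_0\in s+\mathbb N$. By Lemma \ref{thin}, this confines $z(0)$ to a negligible set. Lemma \ref{grad} and Fubini's theorem now prove the claim.

By Fubini's theorem again, almost every $u$ satisfies $S_su\notin\mathcal B$ for Lebesgue almost every $s\in[0,1)$. For such $u$, concavity and Fatou's lemma give
\begin{equation}\label{liminf}
\liminf_{T\to\infty}\Ent(\mu_T(u),\cP^k)\ge\int_0^1\liminf_{l\to\infty}\Theta_l(S_su)\,ds\ge kh .
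\end{equation}

It remains to treat all partitions at once. Let $\mathcal V(\cP,k,h)$ be the interior of $\{\mu:\Ent(\mu,\cP^k)<kh\}$ in the compact metrizable space of probability measures on $\cX$. Discarding the part of an orbit before it enters $\cX$ changes $\mu_T(u)$ by $O(1/T)$ in total variation. So \eqref{liminf} shows that $\cM(u)$ misses $\mathcal V(\cP,k,h)$ for almost every $u$. Countably many of these open sets have the same union as all of them. Hence $\cM(u)$ misses the whole union for almost every $u$. Finally, if $\mu$ is invariant and $\cP$ has $\mu$-null boundaries, then $\Ent(\cdot,\cP^k)$ is continuous at $\mu$. The inequality $\Ent(\mu,\cP^k)<kh_0$ would therefore place $\mu$ in that union.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
System \eqref{sys} has $m+4=5+\lfloor d/2\rfloor$ components. Lemma \ref{dead} and the bound $C_1$ give deadness and statement 1.

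For statement 2, let the pattern of $u$ converge to a stable one, and take $t_0$ as in Proposition \ref{expand}. On passing to infinitesimal differences, the inequality in (E) holds for every solution of the linearized $z$-equation. By \eqref{pos} and the density in Lemma \ref{thin}, there is an $N$-dimensional space of perturbations of $z(0)$ on which $\cQ_{z(t_0)}(\xi(t_0))$ is positive definite. All its nonzero elements grow with exponent at least $\lambda\eps$.

Every probability measure on $\cX$ admits a fine partition with null boundaries. So Proposition \ref{entropy} gives $h(\mu)\ge h_0$, which is the lower bound in statement 3.

The upper bound is standard. On $\cX$ we have $\|S_1u-S_1u'\|_{H^1}\le C_3\|u-u'\|$, with $C_3$ independent of $\Omega$. The number of eigenvalues of $-\Delta$ not exceeding $64C_3^2$ is $O(|\Omega|)$. The higher modes of a function in the $H^1$ ball of radius $C_3$ have $L^2$ norm at most $\frac18$. So this ball is covered by $e^{C|\Omega|}$ sets of $L^2$ diameter at most one. By scaling, the image under $S_1$ of any subset of $\cX$ is covered by $e^{C|\Omega|}$ sets of no larger $L^2$ diameter. The $L^2$ metric induces the topology of the compact set $\cX$. Hence the topological entropy of $S_1$ on $\cX$, and with it $h(\mu)$, is at most $C|\Omega|$.
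\end{proof}

\section{The infinite-volume limit}

\begin{proof}[Proof of Corollary \ref{limit}]
Choose each $u_k$ as in Proposition \ref{entropy}, and recall that $h_0\ge c|\Omega_k|$. Define $\cX_\infty\subset C(\R^d;\R^n)$ by the same bounds as $\cX$. It is compact, and it contains the set $\cX$ of each $\Omega_k$. Duhamel's formula with the weight $e^{-|x|}$ shows that $S_t$ is continuous on it. Hence limit points exist and are invariant. Pass to a subsequence with $\bar\mu_k\to\mu_\infty$.

Choose a finite partition $\cP_1$ of $\cX_\infty$ such that two functions in one atom differ by at most $1/(2C_2)$ on $[0,1]^d$. We may take its boundaries to be null for $\mu_\infty$ and for all $\bar\mu_k$. Let $\cP_l$ be the join of the partitions $(S_t\mathsf T_j)^{-1}\cP_1$ over $(t,j)\in\{0,\dots,l-1\}^{d+1}$.

Fix $l$ and put $I=\lceil L_k/l\rceil$. For almost every $x$, the join of $\mathsf T_{x+j}^{-1}\cP_1$ over $j\in\{0,\dots,lI-1\}^d$ restricts to a fine partition for $\Omega_k$ with $\mu_k$-null boundaries. Proposition \ref{entropy} and subadditivity give
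\[
l\,cL_k^d\le\sum_{i\in\{0,\dots,I-1\}^d}\Ent\big((\mathsf T_{x+li})_*\mu_k,\cP_l\big).
\]
Averaging over $x\in\Omega_k$ and using concavity, we get $l\,cL_k^d\le I^d\Ent(\bar\mu_k,\cP_l)$. Letting $k\to\infty$ yields $\Ent(\mu_\infty,\cP_l)\ge c\,l^{d+1}$ for every $l$, as required.
\end{proof}

\section{Extensive chaos in networks of dead cells}

On a graph the cells themselves serve as spots. The pattern only has to tell each cell that it is not alone.

\begin{proof}[Proof of Theorem \ref{net}]
Consider
\[
\dot w=\delta\Delta w+w-w^3-v,\qquad \tau\dot v=\Delta v-v+\tfrac65w,\qquad \dot z=\delta\Delta z+\Phi(w,z).
\]
The first two equations are \eqref{pat} with $m=\ell=1$, $b(w)=w$ and $\sigma=\frac65$. As $b'=1$, inequality \eqref{lyap} holds at all times if $\tau<1$ is a small absolute constant. The function $\mathcal E$ is proper and bounded below, so all solutions $(w,v)$ are bounded and Lemma \ref{grad} applies. At an equilibrium, the maximum principle gives $\|v\|_\infty\le\frac65\|w\|_\infty$ and $\|w\|_\infty^2\le\frac{11}5$.

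Let $\delta_0\le\frac1{20}$. Testing $E''\ge0$ on the indicator of a vertex $i$ gives
\[
3w_i^2\ge1-\delta_0-\tfrac65J_{ii}.
\]
The operator $-\Delta$ dominates the Laplacian of a single edge at $i$, so $J_{ii}\le\frac23$. Thus every stable pattern has $|w_i|>\frac15$ at \emph{every} vertex. For an isolated cell, in contrast, the only equilibrium is $w=v=0$. It attracts all solutions by Lemma \ref{grad}. Its Jacobian has trace $1-1/\tau<0$ and determinant $1/(5\tau)>0$.

Let $\theta:\R\to[0,1]$ be smooth, equal to $0$ near $w=0$ and to $1$ for $|w|\ge\frac15$. Put
\[
\Phi_0(w,z)=\theta(w)g(z)-(1-\theta(w))z,
\]
which equals $-z$ for $|z|\ge1$. As in Subsection \ref{s:kin}, choose a polynomial $\Phi$ within $\delta_0$ of $\Phi_0$ in $C^1$ on $\{|w|\le2,\ |z|\le3\}$, with a dissipative leading term in $z$, and with $z\cdot\Phi\le-1$ for $|w|\le2$ and $|z|\ge2$. By the maximum principle, all solutions are global and eventually satisfy $|z_i|\le2$. The field $\Phi(0,\cdot)$ is contracting on $|z|\le3$, so the cell is dead.

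Suppose the pattern converges to a stable one. For large $t$ we have $\theta(w_i)=1$ for all $i$, and hence
\[
|\dot z_i-g(z_i)|\le5\delta_0 .
\]
Since $\|\delta\Delta\|\le2\delta_0$ on $L^2$, any solution $z+\xi$ with $\|\xi\|_\infty<\delta_0$ satisfies
\[
\sum_i|\dot\xi_i-Dg(z_i)\xi_i|^2\le C\delta_0^2\|\xi\|^2,
\]
where $C$ depends only on $g$. For small $\delta_0$, Lemma \ref{reactor} shows that all $z_i$ eventually stay in $U$, and that $\cQ_z(\xi)=\sum_i\xi_i^TQ(z_i)\xi_i$ satisfies $\dot\cQ\ge2\lambda\cQ$.

This is property (E) with $N=|\Omega|$, with $e_j$ the indicator of vertex $j$ and $\zeta_j(y)=y_j$, with rate $\lambda$, and with the threshold $\delta_0$ in place of $1$. Subsection \ref{s:ent} now applies with $h_0=\lambda|\Omega|$, with $\cX$ defined by the supremum bound alone, and with fine partitions of diameter at most $\delta_0/(2C_2)$. For the upper bound, note that $S_1$ has a Euclidean Lipschitz constant on $\cX$ independent of the graph, and that the dimension is $5|\Omega|$.
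\end{proof}

\section{Appendix: The reactor}

\begin{proof}[Proof of Lemma \ref{reactor}]
We use Plykin's example \cite{Pl}; see also \cite[Section 17.2]{KH}. It is a smooth diffeomorphism of the sphere with four repelling fixed points and a hyperbolic attractor that attracts all other points and has a one-dimensional unstable bundle. Take its square and remove a small disc around one repeller. This gives an orientation-preserving embedding $P$ of the closed unit disc $\mathbb D$ into its interior. Its chain recurrent set consists of the attractor and three repelling fixed points.

Any two orientation-preserving embeddings of a closed disc into an open disc are related by a compactly supported isotopy \cite[Chapter 8]{Hi}. So there is a smooth planar vector field $V_\vartheta(x)$, compactly supported in $(\pi,2\pi)\times\operatorname{int}\mathbb D$, whose evolution from $\vartheta=\pi$ to $\vartheta=2\pi$ sends $x/2$ to $P(x)$ for all $x\in\mathbb D$.

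In cylindrical coordinates $(s,\vartheta,y)$ on $\R^3$, start from
\[
\dot s=s(16-s^2),\qquad\dot\vartheta=1,\qquad\dot y=-y .
\]
Put $x=(s-4,y)$. In the tube $|x|<3$ the system reads $\dot x=V^0(x)$, with $x\cdot V^0<0$ for $x\ne0$. Let $\beta(x)\in[0,1]$ be smooth, equal to $0$ on $\mathbb D$ and to $1$ for $|x|\ge2$. Let $\alpha(\vartheta)\ge0$ be smooth and supported in $(0,\pi)$, with integral $\log2$. Replace $V^0$ by
\[
\beta V^0-(1-\beta)\alpha(\vartheta)x+V_\vartheta .
\]
The solid torus $|x|\le1$ is now forward invariant, with return map $P$, and every orbit off the vertical axis enters it. Orbits on the axis tend to the origin, which is a saddle-focus with two unstable directions. The field points into all large spheres, so far away we can interpolate it convexly to $-\zeta$. Rescaling space gives $g$.

The chain recurrent set $\mathcal R$ of the flow $\varphi_t$ of $g$ consists of the origin, three repelling periodic orbits and the suspended Plykin attractor. Over $\mathcal R$ there is thus a continuous invariant splitting $E^u\oplus E^{cs}$ with $\dim E^u\ge1$ such that, for some $\lambda>0$ and all $t\ge0$,
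\[
|D\varphi_tp|\ge ce^{2\lambda t}|p|\ \text{ on }E^u,\qquad |D\varphi_tp|\le C|p|\ \text{ on }E^{cs}.
\]
Following the quadratic form method of \cite{Le}, put $Q_0(p)=|p^u|^2-|p^{cs}|^2$. For large $T$, the form $e^{-2\lambda T}\varphi_T^*Q_0-Q_0$ is positive definite over $\mathcal R$. This property, and positivity on $E^u$, persist when $Q_0$ is replaced by a smooth form on $\R^3$ close to it on $\mathcal R$. After this replacement put
\[
Q=\int_0^Te^{-2\lambda t}\varphi_t^*Q_0\,dt .
\]
Then $Q$ is positive on $E^u$, and its Lie derivative satisfies
\[
(g\cdot\nabla)Q+Dg^TQ+Q\,Dg-2\lambda Q=e^{-2\lambda T}\varphi_T^*Q_0-Q_0 .
\]
Multiplying $Q$ by a large constant and cutting it off far away gives (b) on an open neighborhood $U$ of $\mathcal R$.

Suppose (a) fails for a sequence $\eta_k\to0$. Each corresponding curve has an $\omega$-limit point $y_k\notin U$, and we may assume $y_k\to y\notin U$. The $k$th curve returns arbitrarily close to $y_k$ after arbitrarily long times. Given $T'>0$, cut such a return into pieces of duration between $T'$ and $2T'$. By Gronwall's inequality, these give chains from $y$ to $y$ whose jumps tend to zero as $k\to\infty$. So $y\in\mathcal R\subset U$, a contradiction.
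\end{proof}

\end{document}
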